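\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Mixing and Cutoff for Three-Dimensional Monotonic Surfaces\\ at Every Bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monotonic surfaces in $\Z^3$, or lozenge tilings, can be sampled by a Markov chain that adds or removes one cube at a time and favors additions by a factor $\lambda\ge1$. Nearly sharp mixing bounds were known for constant $\lambda>1$ and, on special regions, for $\lambda=1$. We treat every bias, allowing it to depend on the size of the region, and arbitrary boundaries, floors and ceilings. On a region of width $N$ the chain mixes in $\tO(N^3\xi)$ steps, where $\xi=\min\{N,\max\{1,1/\ln\lambda\}\}$. For cubes this is optimal up to logarithmic factors at every $\lambda$. We also bound the relaxation time and the width of the mixing window, and we deduce that the chain on a cube has cutoff as soon as $N\ln\lambda$ exceeds a fixed power of $\ln N$. The proofs rest on an inequality between covariances and influences of increasing functions. It is obtained by using exponentially weighted tower moves in different directions in different parts of the region.
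\end{abstract}

\section{Introduction}

This paper studies how long a local Markov chain needs to generate a random monotonic surface, and how that time depends on the bias. A monotonic surface is the upper boundary of a stack $\sigma$ of unit cubes in which each cube is supported in every coordinate direction. The chain adds or removes single cubes and converges to the distribution proportional to $\lambda^{|\sigma|}$. It is the standard sampler for random tilings. It also describes Ising interfaces at zero temperature and a model of DNA-based self-assembly~\cite{GRS}. Throughout, $N$ is the width of the region, and $\tO$ hides a fixed power of $\ln N$.

In two dimensions the surfaces are staircase walks and the chain is an exclusion process. Wilson~\cite{W} analyzed the unbiased case, and Benjamini et al.~\cite{BBHM} the case of constant bias. Greenberg, Randall and Streib~\cite{GRS} used exponential metrics to handle biases arbitrarily close to one. Levin and Peres~\cite{LP1} found the order of the mixing time across the transition, which occurs at $\ln\lambda\approx1/N$. Labb\'e and Lacoin~\cite{LL} proved cutoff for weak biases: the distance to stationarity drops from nearly one to nearly zero in a window much shorter than the mixing time.

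In three dimensions the surfaces are lozenge tilings. For $\lambda=1$, Luby, Randall and Sinclair~\cite{LRS} introduced a nonlocal chain that moves whole \emph{towers} of cubes, and Wilson~\cite{W} analyzed it sharply. Comparing the local chain with it~\cite{RT,CMST} costs the square of the longest tower and gives $\tO(N^6)$ steps. The predicted answer, known as the Lifshitz law, is $\tO(N^4)$ steps. Caputo, Martinelli and Toninelli~\cite{CMT2} proved this for nearly planar boundaries. The bound $N^{4+o(1)}$ was obtained by Laslier and Toninelli~\cite{LT} when the limit shape has no frozen part, and by Aggarwal and Toninelli~\cite{AT} for the hexagon. These proofs need detailed knowledge of the limit shape.

For $\lambda>1$, the arguments of~\cite{GRS} give rapid mixing in three dimensions once the bias is large enough. Caputo, Martinelli and Toninelli~\cite{CMT1} treated every fixed $\lambda>1$, in boxes with a class of floors and ceilings. They proved mixing in $\tO(N^3)$ steps and a relaxation time of $O(N^2)$ steps. Their constants depend on $\lambda$ in an unspecified way, so the range between $\lambda=1$ and constant bias was left open.

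\subsection{Our results}

We determine the mixing time in three dimensions over this whole range, up to logarithmic factors. The answer is governed by the length
\begin{equation}\label{xi}
\xi=\min\bigl\{N,\ \max\{1,1/\ln\lambda\}\bigr\},
\end{equation}
with $\xi=N$ when $\lambda=1$. Our bounds hold for all \emph{solid} regions. These include boxes with arbitrary floors and ceilings, and the regions arising from lozenge tilings of any simply connected domain.

On a solid region of width $N$, the chain mixes in $\tO(N^3\xi)$ steps and has relaxation time $O(N^2\xi^2\ln^7(2\xi))$ (Theorem~\ref{main}). On a cube it needs $\Omega(N^3\xi)$ steps, so the mixing bound is optimal up to logarithms for every bias (Theorem~\ref{cube}). At the endpoint $\lambda=1$ we obtain the Lifshitz law for every simply connected domain.

We then show that on every solid region the mixing window has length $\tO(N^{5/2}\xi^{3/2})$ (Theorem~\ref{window}). It follows that the chain on a cube has cutoff whenever $\ln\lambda\ge(\ln N)^C/N$, for an absolute constant $C$. Thus cutoff persists to within logarithmic factors of the transition to unbiased behavior.

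The main obstacle is that towers can be long. We observe that, apart from a few cubes on each line, a cube typically lies in long towers in at most one of the three directions. We then combine the three kinds of tower moves by successive conditioning. The resulting inequality holds only at equilibrium, so we keep the chain below an equilibrium distribution whose floor and bias decrease over time. The idea of a barrier with decreasing tilt comes from Aggarwal and Toninelli~\cite{AT}, who use tilted limit shapes. We use the tilted distributions themselves and need no information about limit shapes.

Section~\ref{chain} defines the regions and the chain. Section~\ref{towers} proves the covariance inequality. Section~\ref{fast} derives the upper bounds, and Section~\ref{cutoff} proves cutoff and the lower bound. The last section lists the questions that remain.

\section{The Markov chain}\label{chain}

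We identify cubes with points of $\Z^3$ and write $u_1,u_2,u_3$ for the unit vectors. In a finite region $R\subset\Z^3$, write $x\preceq y$ if $y$ can be reached from $x$ by steps $u_i$ inside $R$. A \emph{downset} is a subset $\sigma\subseteq R$ that is closed downward under $\preceq$. A cube is \emph{addable} or \emph{removable} if adding or removing it gives another downset. A \emph{diagonal} is a line parallel to $(1,1,1)$.

\begin{definition}
A region $R$ is \emph{solid} if
\begin{enumerate}
\item[(i)] $x,\ x+u_i,\ x+u_i+u_j\in R$ implies $x+u_j\in R$, and
\item[(ii)] any two cubes of $R$ on the same diagonal are comparable.
\end{enumerate}
It has \emph{width} $N$ if each difference $x_i-x_j$ takes its values on $R$ in an interval of $N$ integers. Its \emph{span} $\alpha$ is the number of diagonals that meet it.
\end{definition}

Condition (i) lets us exchange consecutive steps of a path. This gives the \emph{box property}: if $x\preceq y$, then every lattice point $z$ between them coordinatewise satisfies $z\in R$ and $x\preceq z\preceq y$. Hence a solid region of width $N$ has $\alpha\le N^2$ and $|R|\le N^3$, and its chains have at most $3N$ cubes.

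Boxes are solid. The lozenge tilings of a simply connected domain are the downsets of the set $R$ of cubes between its lowest and highest tilings~\cite{T,LRS}. This set is solid as well. Indeed, its cubes project to interior vertices of the domain. So a neighbor above a cube of $R$ cannot lie under the lowest tiling, and a neighbor below a cube of $R$ must lie under the highest. This gives (i), and the same reasoning around a triangle gives (ii). The width is at most a constant times the diameter of the domain.

\paragraph{Intervals.} For downsets $\zeta\subseteq\zeta'$, the \emph{interval} $[\zeta,\zeta']$ consists of the downsets between the floor $\zeta$ and the ceiling $\zeta'$. They correspond to the downsets of the \emph{free region} $\zeta'\setminus\zeta$, which is again solid. For $A\subseteq R$, the downsets that agree with a given one outside $A$ form an interval whose free region lies in $A$.

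\paragraph{Heights.} An \emph{$i$-rod} is a maximal set of consecutive cubes $x,x+u_i,x+2u_i,\dots$ in the region. It has at most $N$ cubes. If the rod $v$ occupies the levels $\underline v<x_i\le\overline v$, its \emph{height} is $z_v=\underline v+|\sigma\cap v|$. Say that $v$ \emph{precedes} $v'$ if $x\in v$ and $x+u_j\in v'$ for some $x$ and some $j\ne i$. In that case (i) gives $\underline{v'}\le\underline v$ and $\overline{v'}\le\overline v$. Therefore the downsets correspond to the integer vectors $z$ with
\begin{equation}\label{heights}
\underline v\le z_v\le\overline v\ \text{ for all }v,\qquad z_{v'}\le z_v\ \text{ whenever $v$ precedes $v'$.}
\end{equation}

By (ii), each diagonal contains at most one addable and at most one removable cube. The following is the chain of~\cite{GRS}.

\medskip\noindent{\bf The Markov chain $\cM$ with bias $\lambda\ge1$}

\smallskip\noindent{\tt Repeat:}
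\begin{itemize}
\item {\tt Pick a diagonal meeting $R$ and a sign, both uniformly.}
\item {\tt On $+$, add the addable cube of that diagonal, if there is one.}
\item {\tt On $-$, with probability $1/\lambda$ remove its removable cube, if there is one.}
\end{itemize}

This chain is reversible for $\pi(\sigma)\propto\lambda^{|\sigma|}$. Let $\tau(\varepsilon)$ be the least number of steps after which the total variation distance from $\pi$ is at most $\varepsilon$, from every start. The \emph{relaxation time} is the inverse of the spectral gap. We use standard facts about these quantities from~\cite{LP2}, including $\tau(\varepsilon)\le\tau(1/4)\lceil\log_2\varepsilon^{-1}\rceil$.

Most of the analysis takes place in continuous time, with steps occurring at rate $2\alpha$. Each addable cube is then added at rate $1$, and each removable cube is removed at rate $1/\lambda$. This makes sense for all $\lambda>0$. We write $\cL$ for the generator and $P_t=e^{t\cL}$. ``Mixing time'' without a stated accuracy means accuracy $1/4$.

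The \emph{cube coupling} gives each cube one clock for additions and one for removals, shared by all copies of the chain. It preserves inclusion, even between chains on two intervals whose floors are ordered and whose ceilings are ordered. Consequently $P_tf$ is increasing whenever $f$ is. Also, conditional expectations of an increasing function, given the cubes outside a set, are increasing. On any interval, increasing functions have nonnegative covariance, by the FKG inequality.

Let $\Delta(t)$ be the expected number of cubes at time $t$ starting from $R$, minus the same quantity starting from $\emptyset$.

\begin{lemma}\label{delta}
From any start, the distance from $\pi$ is at most $\Delta(t)$ at time $t$, and at most $2\Delta(t)$ after $\lceil2\alpha t\rceil$ steps of $\cM$.
\end{lemma}

\begin{proof}
Giving all copies of $\cM$ the same random choices preserves inclusion. Let $p_n$ be the probability that the copies started from $R$ and $\emptyset$ differ after $n$ steps. Then $p_n$ is nonincreasing and bounds the distance from $\pi$. If $n$ is Poisson with mean $2\alpha t$, then $\E p_n\le\Delta(t)$. A Poisson variable with integer mean has that mean as a median, so $n\le\lceil2\alpha t\rceil$ with probability at least $1/2$. The first claim also holds for $\lambda<1$, by the cube coupling.
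\end{proof}

All constants below are absolute unless stated otherwise.

\section{Tower moves with exponential weights}\label{towers}

Path coupling with single cubes fails in three dimensions when $\lambda$ is near one, because a disagreement can spread in three ways and be repaired in only two. We replace it by an inequality at equilibrium.

Fix an interval of $R$ with free region $Q$, and let $\mu$ be $\pi$ conditioned on this interval. Put $\nabla_xf(\sigma)=f(\sigma\cup x)-f(\sigma)$ if $x$ is addable, and $\nabla_xf(\sigma)=0$ otherwise. Define the \emph{total influence} and the \emph{wall function} by
\[
I(f)=\sum_{x\in Q}\E_\mu\nabla_xf,\qquad
W_Q=\#\{x\in R\setminus Q\text{ addable}\}-\lambda^{-1}\#\{x\in R\setminus Q\text{ removable}\}.
\]
Here addable and removable refer to $R$, so $W_Q$ counts the moves blocked by the floor and ceiling. It is increasing on the interval.

\begin{theorem}\label{covthm}
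There is a constant $C\ge1$ with the following property. Let $R$ be solid of width $N\ge C$, let $|\ln\lambda|\le2/N$, and put $K=C\ln^6N$. On any interval $[\zeta,R]$, every increasing $f$ with values in $[0,1]$ satisfies
\[
\Cov_\mu\bigl(f,\ W_Q+|\sigma|/N^2\bigr)\le K\,I(f)+N^{-10}.
\]
\end{theorem}

\subsection{Towers in one direction}

The first two lemmas hold for every $\lambda>0$ and every interval. Fix a direction $i$ and let $j,k$ be the other two. The \emph{$i$-tower} of $\sigma$ in an $i$-rod of $Q$ is the set of cubes of that rod whose state can vary when $\sigma$ is held fixed outside the rod. These cubes are consecutive. If $x\in Q$ is addable, let $b_i$ be the number of absent cubes in its tower and $a_i-1$ the number of present ones. The tower has length $\ell_i=a_i+b_i-1$.

Call $x\in R\setminus\sigma$ an \emph{$i$-valley} if neither $x-u_j$ nor $x-u_k$ lies in $R\setminus\sigma$. Call $x\in\sigma$ an \emph{$i$-peak} if neither $x+u_j$ nor $x+u_k$ lies in $\sigma$. These are the valleys and peaks of the staircase walk in the slice through $x$. For $x\in Q$, it makes no difference whether they are defined in $R$ or in $Q$.

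The absent cubes of the towers are exactly the $i$-valleys in $Q$. To see this, suppose $x$ is an $i$-valley, $x'\preceq x$ lies in the same rod, and $x'-u_j\in Q$. The box property gives $x'-u_j\preceq x-u_j\in Q$, so $x'-u_j$ is present. The same holds for $k$, so all absent cubes of the rod up to $x$ can be added. The converse is clear. In the same way, the present cubes of the towers are exactly the $i$-peaks in $Q$.

Given $\varphi:\Z\to[0,\infty)$, define
\[
w_0(x)=\lambda^{x_i-(x_j+x_k)/2},\qquad w(x)=w_0(x)\,\varphi(x_j-x_k),
\]
\[
D(\sigma)=\sum_{x\in Q}w(x)\bigl(\lambda^{-1}\mathbf 1[x\text{ is an $i$-peak}]-\mathbf 1[x\text{ is an $i$-valley}]\bigr).
\]
For $\lambda=1$, the next two lemmas restate the tower computation of Luby, Randall and Sinclair~\cite{LRS} with Wilson's weights~\cite{W}. The second is the two-dimensional exponential metric computation of~\cite{GRS}, applied in each slice.

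\begin{lemma}\label{flow}
For every function $f$,
\[
\E_\mu[fD]=\sum_{x\in Q}w(x)\,\E_\mu\Bigl[\Bigl(\sum_{r=0}^{a_i-1}\lambda^{-r}\Bigr)\Bigl(\sum_{r=0}^{b_i-1}\lambda^{r}\Bigr)\nabla_xf\Bigr].
\]
In particular $\E_\mu D=0$, so the left side equals $\Cov_\mu(f,D)$.
\end{lemma}

\begin{proof}
A \emph{jump} is a pair $\sigma\subsetneq\sigma'$ in the interval whose difference lies in one $i$-rod. Let $x_-$ and $x_+$ be the lowest and highest cubes of the difference. Jumps correspond bijectively to pairs $(\sigma,x_+)$ with $x_+$ an $i$-valley. They also correspond bijectively to pairs $(\sigma',x_-)$ with $x_-$ an $i$-peak. Since $w(x+u_i)=\lambda w(x)$, we have $\mu(\sigma)w(x_+)=\lambda^{-1}\mu(\sigma')w(x_-)$. Hence
\[
\E_\mu[fD]=\sum_{\text{jumps}}\mu(\sigma)w(x_+)\bigl(f(\sigma')-f(\sigma)\bigr).
\]
Split each jump into single additions. The addition of $x$ to a downset $\rho$ occurs in one jump for each $0\le r<a_i$ and $0\le r'<b_i$. That jump has weight $\lambda^{-r}\mu(\rho)\,\lambda^{r'}w(x)$.
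\end{proof}

\begin{lemma}\label{incr}
Let $y\in Q$ be addable and put $c=y_j-y_k$. Then
\[
\nabla_yD\ \ge\ \lambda^{-1/2}w_0(y)\bigl[(\lambda^{1/2}+\lambda^{-1/2})\varphi(c)-\varphi(c+1)-\varphi(c-1)\bigr].
\]
The right side may be increased by $\lambda^{-1/2}w_0(y)\min\{\varphi(c+1),\varphi(c-1)\}$ for each cube $y\pm u_j$ or $y\pm u_k$ of $R\setminus Q$ that becomes addable or ceases to be removable when $y$ is added.
\end{lemma}

\begin{proof}
The cube $y$ turns from an $i$-valley into an $i$-peak, which contributes $(1+\lambda^{-1})w(y)$. The only other possible changes are that $y+u_j$ or $y+u_k$ becomes a valley, and that $y-u_j$ or $y-u_k$ ceases to be a peak.

At most one of $y+u_j$ and $y-u_k$ changes. Indeed, if both lie in $R$, then so does $y+u_j-u_k$. The first change needs this cube to be present, and the second needs it to be absent. The cost of the change is
\[
w(y+u_j)=\lambda^{-1}w(y-u_k)=\lambda^{-1/2}w_0(y)\varphi(c+1),
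\]
and it is paid only if the changing cube lies in $Q$. The pair $y+u_k$, $y-u_j$ behaves in the same way, with $\varphi(c-1)$. Finally, a cube of either pair that becomes addable or ceases to be removable is the changing cube of that pair.
\end{proof}

Now let $|\ln\lambda|\le2/N$. Translate $R$ so that it contains the origin, and take $\varphi(c)=\max\{2-c^2/N^2,0\}$. All the weights that occur then lie between two positive constants, and the bracket in Lemma~\ref{incr} is at least $2/N^2$.

Let $D_i$ and $D_{i'}$ be the resulting functions for two different directions. Each of the three axes is transverse to $i$ or to $i'$. So the extra terms in Lemma~\ref{incr} account for every increment of $W_Q$. Thus $C(D_i+D_{i'})-W_Q-|\sigma|/N^2$ is increasing for a suitable constant $C$. By the FKG inequality and Lemma~\ref{flow}, on any interval and for any increasing $f$,
\begin{equation}\label{pair}
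\Cov_\mu\bigl(f,\ W_Q+|\sigma|/N^2\bigr)\le C'\sum_{x\in Q}\E_\mu\bigl[(\ell_i^2+\ell_{i'}^2)\nabla_xf\bigr].
\end{equation}
It remains to deal with long towers.

\subsection{Where towers are long}

From now on we work in the setting of Theorem~\ref{covthm}, with $N$ large. We need a version of the log-concavity theorem of Daykin, Daykin and Paterson~\cite{DDP}. Proofs of this kind, by a shift and the four functions theorem, appear in work of Chan and Pak~\cite{CP}.

\begin{lemma}\label{logc}
Let $E$ be the set of integer vectors $(z,t)$ that satisfy \eqref{heights} for $Q$, together with some further inequalities. Suppose each of these bounds one variable, or the difference of two variables, by a constant. Let $E_t=\{z:(z,t)\in E\}$. Then $\mu(E_s)\mu(E_t)\le\mu(E_{s+1})\mu(E_{t-1})$ for $s<t$.
\end{lemma}

\begin{proof}
Let $z\in E_s$ and $z'\in E_t$. Checking each inequality shows that $(z+\mathbf1)\wedge z'\in E_{s+1}$ and $z\vee(z'-\mathbf1)\in E_{t-1}$. Give each vector the weight $m(z)=\lambda^{\sum_vz_v}$. The four functions theorem~\cite{AD} states that $m(\mathcal A)m(\mathcal B)\le m(\mathcal A\wedge\mathcal B)\,m(\mathcal A\vee\mathcal B)$ for finite sets $\mathcal A,\mathcal B$ of vectors. Apply it with $\mathcal A=E_s+\mathbf1$ and $\mathcal B=E_t$. The factors caused by the shift cancel.
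\end{proof}

The cube at level $t$ of a rod $v$ is addable with $b_i\ge r$ exactly when $z_v=t-1$, $t+r-1\le\overline v$, and $z_{v'}\ge t+r-1$ for every $v'$ preceding $v$. Taking $r=1$ and varying $t$ shows that
\[
p(x)=\mu(x\text{ is addable})
\]
is log-concave along each rod, with no internal zeros. Fixing $t$ and varying $r$ gives
\begin{equation}\label{tail}
\mu(b_i\ge r+1\mid x\text{ addable})\le\mu(b_i\ge2\mid x\text{ addable})^r.
\end{equation}
The same bound holds for $a_i$, by using $-r$ as the variable.

Put $H=\lceil460\ln N\rceil$. Let $S_i$ be the set of cubes of $Q$ that lie in an $i$-tower of length greater than $H$ with probability greater than $N^{-20}$.

\begin{lemma}\label{few}
Each $i$-rod of $Q$ contains at most $H$ cubes of $S_i\cap(S_j\cup S_k)$.
\end{lemma}

\begin{proof}
Let $x\in S_i$. Given the configuration outside its rod, each state of its tower has probability at least $e^{-2}/(N+1)$. So $\mu(x\text{ addable},\ \ell_i>H)\ge N^{-22}$, and in particular $p(x)\ge N^{-22}$. Given that $x$ is addable, one of the events $a_i-1\ge H/2$ and $b_i-1\ge H/2$ has probability at least $N^{-23}$. By \eqref{tail}, one of the events $a_i\ge2$ and $b_i\ge2$ then has conditional probability at least $N^{-46/H}>0.9$.

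Suppose that also $x\in S_j$, so the same holds in direction $j$. The events $b_i\ge2$ and $a_j\ge2$ are disjoint, since the first needs $x+u_i-u_j$ to be present and the second needs it to be absent. Likewise $a_i\ge2$ and $b_j\ge2$ are disjoint. Hence either $\{b_i,b_j\ge2\}$ or $\{a_i,a_j\ge2\}$ has conditional probability at least $0.8$.

In the first case, $x+u_i$ is addable to both $\sigma\cup\{x\}$ and $\sigma\cup\{x,x+u_j\}$ on this event. These two maps are injective and have disjoint images, so
\[
p(x+u_i)\ge0.8(\lambda+\lambda^2)\,p(x)\ge1.5\,p(x).
\]
In the second case we remove $x-u_i$, or both $x-u_i$ and $x-u_j$, and obtain $p(x-u_i)\ge1.5\,p(x)$.

Since $p$ is log-concave along the rod, it grows by a factor of at least $1.5$ at every step between two cubes of the first kind. As $N^{-22}\le p\le1$ at these cubes, there are at most $1+55\ln N$ of them. The same bound holds for the second kind.
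\end{proof}

\subsection{Combining the directions}

\begin{proof}[Proof of Theorem~\ref{covthm}]
We average $f$ over the nested sets
\[
A_0=\emptyset,\qquad A_1=S_3,\qquad A_2=S_2\cup S_3,\qquad A_3=Q.
\]
Let $\cF_n$ be generated by the cubes outside $A_n$, and put $f_n=\E_\mu[f\mid\cF_n]$. Each $f_n$ is increasing, takes values in $[0,1]$, and has $\nabla_xf_n=0$ for $x\in A_n$. Write $G=W_Q+|\sigma|/N^2$. Then
\begin{equation}\label{total}
\Cov_\mu(f,G)=\sum_{n=1}^3\Gamma_n,\qquad\Gamma_n=\E_\mu\Cov_\mu(f_{n-1},G\mid\cF_n)\ge0.
\end{equation}

Let $U_n$ be the number of addable cubes in $Q\setminus A_n$, minus $\lambda^{-1}$ times the number of removable ones. Detailed balance gives $\sum_{x\in Q\setminus A_n}\E_\mu\nabla_xg=-\E_\mu[gU_n]$ for every $g$. Therefore
\begin{align*}
I(f_n)=-\E_\mu[f_nU_n]&=-\E_\mu[f_{n-1}U_n]+\E_\mu\Cov_\mu(f_{n-1},U_n\mid\cF_n)\\
&\le I(f_{n-1})+\E_\mu\Cov_\mu(f_{n-1},U_n\mid\cF_n).
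\end{align*}
Conditioning on $\cF_n$ gives an interval with some free region $Q'\subseteq A_n$. Cubes of $A_n\setminus Q'$ are neither addable nor removable there, so its wall function is $W_{Q'}=W_Q+U_n$. Applying \eqref{pair} on these intervals gives
\begin{equation}\label{stage}
I(f_n)+\Gamma_n\le I(f_{n-1})+C'\sum_{x\in A_n\setminus A_{n-1}}\E_\mu\bigl[(\ell_i^2+\ell_{i'}^2)\nabla_xf_{n-1}\bigr],
\end{equation}
where the towers are now those of $Q'$. We use the directions $\{i,i'\}=\{1,2\}$, $\{1,3\}$ and $\{2,3\}$ for $n=1$, $2$ and $3$, respectively.

Call $\sigma$ \emph{typical} if, for each $i$, all its $i$-towers in $Q$ of length greater than $H$ lie in $S_i$. This fails with probability at most $3N^{-17}$. We claim that for typical $\sigma$ all the tower lengths in \eqref{stage} are at most $H$. A tower of $Q'$ lies in $A_n$ and is contained in a tower of $Q$. So a longer $i$-tower through $x$ would lie in $S_i\cap A_n$. There are three cases.
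\begin{itemize}
\item For $n=1$, this contradicts Lemma~\ref{few} for both $i=1$ and $i=2$.
\item For $n=2$, it contradicts Lemma~\ref{few} if $i=1$, and it contradicts $x\notin S_3$ if $i=3$.
\item For $n=3$, it contradicts $x\notin S_2\cup S_3$.
\end{itemize}
For atypical $\sigma$ we use $\ell_i\le N$. Thus
\[
I(f_n)+\Gamma_n\le O(H^2)\,I(f_{n-1})+O(N^{-12}).
\]
Iterating this three times and using \eqref{total} gives $\Cov_\mu(f,G)\le O(H^6)I(f)+O(H^4N^{-12})$.
\end{proof}

\section{Fast mixing of the biased Markov chain}\label{fast}

We now prove the upper bounds. Recall $\xi$ from \eqref{xi}, and write $\beta=\ln\lambda$.

\begin{theorem}\label{main}
Let $R$ be a solid region of width $N\ge2$ and span $\alpha$, and let $\lambda\ge1$.
\begin{enumerate}
\item The relaxation time of $\cM$ is $O(\alpha\xi^2\ln^7(2\xi))$.
\item For $\varepsilon\le1/4$, we have $\tau(\varepsilon)=\tO(\alpha N\xi\ln\varepsilon^{-1})$. If $\beta\le1/N$, then $\tau(\varepsilon)=O(\alpha N^2\ln^7N\ln\varepsilon^{-1})$.
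\end{enumerate}
\end{theorem}

We first treat $\beta\le1/N$. For larger biases, we apply that case to pieces of width about $\xi$.

\subsection{Biases close to one}

\begin{lemma}\label{small}
If $R$ is solid of width $N\ge2$ and $|\beta|\le1/N$, then $\Delta(t)\le1/8$ for some $t=O(N^2\ln^7N)$.
\end{lemma}

\begin{proof}
For bounded $N$ there are finitely many posets and $\lambda$ lies in a compact set, so we may assume $N$ is large. For $\beta\le\theta\le\beta+1/N$ and a downset $\zeta$, let $\mu^\zeta_\theta$ be the distribution proportional to $e^{\theta|\sigma|}$ on $[\zeta,R]$. We show that the chain started from $R$ stays stochastically below $\mu^\zeta_\theta$, up to a small error, while first $\zeta$ and then $\theta$ is lowered.

Let $g$ be increasing with values in $[0,1]$, and write $\mu=\mu^\zeta_\theta$. Define $I$ and $W_Q$ using the bias $e^\theta$. Let $r_x$ be the indicator that $x$ is removable, and put
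\[
J(g)=\sum_{x\in\zeta}\E_\mu\bigl[r_x\,(g(\sigma)-g(\sigma\setminus x))\bigr]\ge0.
\]
The generator $\cL$ has bias $e^\beta$, so detailed balance for $\mu$ gives
\begin{equation}\label{force}
-\mu(\cL g)=(e^{\theta-\beta}-1)I(g)+e^{-\beta}J(g)\ \ge\ (\theta-\beta)I(g)+e^{-\beta}J(g).
\end{equation}
Both $W_Q$ and $|\sigma|$ are increasing. Hence Theorem~\ref{covthm} bounds each of $\Cov_\mu(g,W_Q)$ and $\Cov_\mu(g,|\sigma|)/N^2$ by $KI(g)+N^{-10}$.

\smallskip\noindent\emph{Lowering the floor.} Let $x$ be a maximal cube of $\zeta$. The downsets in $[\zeta\setminus x,R]$ that omit $x$ are the sets $\sigma\setminus x$ with $\sigma\supseteq\zeta$ and $r_x(\sigma)=1$. So
\[
\mu^\zeta_\theta(g)-\mu^{\zeta\setminus x}_\theta(g)=\frac{e^{-\theta}}{1+e^{-\theta}\mu(r_x)}\Bigl(\Cov_\mu(g,-r_x)+\E_\mu\bigl[r_x(g(\sigma)-g(\sigma\setminus x))\bigr]\Bigr).
\]
Both terms in the parentheses are nonnegative. Summing over the maximal cubes of $\zeta$ gives
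\begin{equation}\label{erode}
\sum_x\bigl(\mu^\zeta_\theta(g)-\mu^{\zeta\setminus x}_\theta(g)\bigr)\le\Cov_\mu(g,W_Q)+e^{-\theta}J(g)\le KI(g)+N^{-10}+e^{-\beta}J(g).
\end{equation}

Fix $\theta=\beta+1/N$. Let $\zeta_s$ start at $R$ and lose each maximal cube at rate $1/(KN)$, and put $t_1=20KN^2$. For increasing $f$ with values in $[0,1]$, set $\Phi(s)=\E\,\mu^{\zeta_s}_\theta(P_{t_1-s}f)$. The derivative $\Phi'(s)$ is the expectation of the left side of \eqref{force} minus $1/(KN)$ times the left side of \eqref{erode}, with $g=P_{t_1-s}f$. Hence $\Phi'(s)\ge-N^{-11}/K$.

The time at which $\zeta_s$ becomes empty is the largest sum of waiting times along a maximal chain of $R$. There are at most $N^33^{3N}$ such chains, each with at most $3N$ cubes. By an exponential moment bound, $\zeta_{t_1}\ne\emptyset$ with probability at most $N^33^{3N}2^{3N}e^{-10N}$. Since $\Phi(0)=P_{t_1}f(R)$, we conclude that
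\begin{equation}\label{phase1}
P_{t_1}f(R)\le\mu^\emptyset_{\beta+1/N}(f)+O(N^{-9}).
\end{equation}

\smallskip\noindent\emph{Lowering the bias.} Put $\theta_s=\beta+N^{-1}e^{-s/(KN^2)}$ and $t_2=11KN^2\ln N$. Let $\Psi(s)=\mu^\emptyset_{\theta_s}(g)$, where $g=P_{t_2-s}f$. By \eqref{force} and Theorem~\ref{covthm},
\[
\Psi'(s)=-\frac{\theta_s-\beta}{KN^2}\Cov_\mu(g,|\sigma|)-\mu(\cL g)\ \ge\ -\frac{\theta_s-\beta}{K}\,N^{-10}.
\]
Integrating gives $\Psi(0)\le\Psi(t_2)+N^{-9}$. Since $\theta_{t_2}-\beta=N^{-12}$ and $|\sigma|\le N^3$, we also have $\Psi(t_2)\le\pi(f)+N^{-9}$. Applying \eqref{phase1} to $P_{t_2}f$ now yields
\[
P_{t_1+t_2}f(R)\le\pi(f)+O(N^{-9}).
\]

Take $f=|\sigma|/N^3$. The expected size of the chain started from $R$ is then within $O(N^{-6})$ of its stationary value. This remains true at later times, because that expected size is nonincreasing. Reflecting $R$ through the origin and taking complements replaces $\beta$ by $-\beta$ and rescales time by a bounded factor. So the same holds for the chain started from $\emptyset$.
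\end{proof}

Together with Lemma~\ref{delta}, this proves Theorem~\ref{main} when $\beta\le1/N$, since the relaxation time is at most a constant times the mixing time.

\subsection{Cutting the region into strips}

For the rest of this section assume $\beta\ge1/N$, so that $\xi=\max\{1,1/\beta\}$. We may also assume that $N$ is large, since increasing a bounded $N$ changes only the constants. Put
\[
m=\max\{1,\lfloor1/(4\beta)\rfloor\},\qquad\kappa=1/\cosh(\beta m/2).
\]
Then $\ln(1/\kappa)=\Omega(\max\{1,\beta\})$. Times in this subsection refer to the continuous chain.

We use the censoring theorem of Peres and Winkler~\cite{PW}. It says that if a monotone heat-bath chain starts from its maximal state, then suppressing updates on a deterministic schedule makes its law stochastically larger. The symmetric statement holds for the minimal state. Our chain is a heat-bath chain that updates each cube at rate $1+1/\lambda$.

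\begin{lemma}\label{strips}
Let $Q$ be solid of width $N'\ge2$, and fix $j\ne k$. Call a solid subset of $Q$ a \emph{strip} if $x_j-x_k$ takes its values on it in an interval of $2m-1$ integers.
\begin{enumerate}
\item If every strip has relaxation time at most $T$, then $Q$ has relaxation time $O(T)$.
\item If every strip has mixing time at most $T$, then $Q$ has mixing time $O((N'/\xi+\ln N')\,T\ln N')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let \emph{column} $c$ consist of the cubes with $x_j-x_k=c$. Consider an ideal process that runs in rounds. Odd rounds freeze the columns $c\equiv0\pmod{2m}$, and even rounds freeze the columns $c\equiv m\pmod{2m}$. Each round resamples all the other cubes from their conditional distribution. In a round the free region splits into independent strips.

Let $i$ be the third direction, and let $g_c(\sigma)$ be the sum of $w_0(x)$ over the cubes of $\sigma$ in column $c$. Let $d_c\ge0$ be the expectation of $g_c$ for the ideal process started from $Q$, minus its expectation starting from $\emptyset$. Let $D^c$ be the function $D$ with $\varphi=\mathbf1_{\{c\}}$.

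After a round, the density of either process with respect to the stationary distribution depends only on the frozen columns. So by Lemma~\ref{flow}, $D^c$ has mean zero under both laws for each unfrozen $c$. By Lemma~\ref{incr}, the function
\[
\lambda^{1/2}D^c-2\cosh(\beta/2)\,g_c+g_{c-1}+g_{c+1}
\]
is increasing. The two laws are stochastically ordered, so $2\cosh(\beta/2)\,d_c\le d_{c-1}+d_{c+1}$ for each unfrozen $c$.

Suppose $d_c\le M$ on the frozen columns, which the round does not change. The maximum principle gives
\[
d_c\le\kappa M\cosh\bigl(\beta(c-c_0)/2\bigr),
\]
where $c_0$ is the midpoint between the two frozen columns surrounding $c$. Thus $d_c\le M$ everywhere, and $d_c\le\kappa M$ on the columns frozen in the next round. The values of $w_0$ on $Q$ differ by a factor of at most $\lambda^{N'}$. So after $n$ rounds the expected sizes of the two ideal processes differ by at most
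\begin{equation}\label{ideal}
(N')^4\lambda^{N'}\kappa^{n-1}.
\end{equation}

For part 1, let $\Pi_0$ and $\Pi_1$ be the two conditional expectation operators, acting on functions of mean zero. The ideal process is monotone, so \eqref{ideal} bounds its distance from stationarity. Hence the eigenvalues of $\Pi_0\Pi_1$ are at most $\kappa^2$. Since $\Pi_0$ and $\Pi_1$ are orthogonal projections, $\|\Pi_0\Pi_1\|\le\kappa$ and $\|\Pi_0+\Pi_1\|\le1+\kappa$. So $(1-\kappa)\Var f$ is at most the sum of the two expected conditional variances. Each of these is at most $T$ times the Dirichlet form of $f$, because the strips are independent.

For part 2, the quantity \eqref{ideal} is below $1/16$ after $O(N'/\xi+\ln N')$ rounds. Imitate each round by censoring the frozen columns for a time $O(T\ln N')$. This reproduces the whole ideal process to within $(N')^{-3}/32$ in total variation. The censoring theorem then gives $\Delta\le1/8$ at the end of the schedule.
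\end{proof}

Apply the lemma first with $x_1-x_2$ and then with $x_2-x_3$. The remaining pieces have width $4m$. If $\beta\le1/4$, then $\beta\le1/(4m)$ and Lemma~\ref{small} applies to them. If $\beta>1/4$, each piece lies on one diagonal and so has at most one cube. In both cases their mixing and relaxation times are $O(\xi^2\ln^7(2\xi))$. This proves part 1 of Theorem~\ref{main}.

Now put
\[
L=\lceil100\,\xi\ln N\rceil,
\]
so that $\lambda^{-L}\le N^{-100}$. Two applications of part 2 of the lemma give a time
\[
t_0=\tO(\xi^2)
\]
at which the chain on any solid region of width $8L$ is within $N^{-100}$ of stationarity, from every start.

\subsection{Filling the region}

We need two facts about equilibrium. Define the \emph{core} of a cube $x$ by
\[
\core(x)=\{y\preceq x:\ x_i-y_i\ge L\text{ for some }i\}.
\]

\begin{lemma}\label{deep}
For any solid region and any cube $x$ in it, $\pi(\core(x)\not\subseteq\sigma)\le N^{-95}$.
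\end{lemma}

\begin{proof}
Lowering the ceiling to $\{y\preceq x\}$ can only increase this probability. The vectors $x-y$, for absent $y$, then form a plane partition. Its weight is $q^{\text{volume}}$ with $q=1/\lambda$, and it is conditioned to lie inside a fixed shape. Removing this condition makes it stochastically larger. By MacMahon's formula~\cite{M}, an unconditioned plane partition has all its parts at most $L$ with probability
\[
\prod_{a,b\ge1}(1-q^{L+a+b-1})\ge1-\frac{q^{L+1}}{(1-q)^2}.
\]
Sum the complementary probabilities over the three directions, and use $1-q\ge1/(2N)$.
\end{proof}

Let $\dist(x,y)=\max_{i,j}|(x_i-x_j)-(y_i-y_j)|$.

\begin{lemma}\label{decay}
Let $Q$ be a solid region whose rods have at most $L$ cubes. If $x,y\in Q$ and $\dist(x,y)\ge4L$, then its stationary distribution $\mu$ satisfies
\[
\mu(y\in\sigma\mid x\in\sigma)-\mu(y\in\sigma\mid x\notin\sigma)\le N^{-90}.
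\]
\end{lemma}

\begin{proof}
Choose $i$ to maximize $y_i-x_i$, and take $\varphi=1$. Then $w_0(y)/w_0(x)\ge\lambda^{2L}$. By Lemma~\ref{incr}, the function $D-(1-\lambda^{-1/2})^2w_0(y)\mathbf1_{y\in\sigma}$ is increasing. The FKG inequality and Lemma~\ref{flow} give
\[
(1-\lambda^{-1/2})^2w_0(y)\Cov(\mathbf1_{x\in\sigma},\mathbf1_{y\in\sigma})\le w_0(x)L^2\lambda^L\mu(x\text{ addable}).
\]
Since $\lambda\ge1$, we have $\mu(x\text{ addable})\le\min\{\mu(x\in\sigma),\mu(x\notin\sigma)\}\le2\Var(\mathbf1_{x\in\sigma})$. The difference in the lemma is the covariance divided by this variance. It is therefore at most $2L^2(4N)^2\lambda^{-L}\le N^{-90}$.
\end{proof}

Let $\Lambda(\sigma)$ be the largest number of absent cubes in any rod of $R$, over all three directions.

\begin{lemma}\label{fill}
Suppose $\Lambda(\sigma)\le r\le N$. Under the cube coupling, the chains started from $\sigma$ and from $R$ agree at time $(\lceil3r/L\rceil+1)t_0=\tO(r\xi+\xi^2)$, with probability at least $1-N^{-10}$.
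\end{lemma}

\begin{proof}
Let $X_t$ be the chain started from $\sigma$. Put $t_1=\lceil3r/L\rceil t_0$ and $t_2=t_1+t_0$, so that $t_2\le N^3$. A stationary chain on a subregion of $R$ makes at most $N^3$ moves per unit time in expectation from any state. So by Lemma~\ref{deep}, it contains a given core throughout a period of length $N^3$, except with probability $2N^{-89}$.

\smallskip\noindent\emph{The cores fill up.} Let $\rho(x)$ be the number of cubes in the longest chain of $R\setminus\sigma$ ending at $x$, with $\rho(x)=0$ for $x\in\sigma$. The box property gives $\rho(x)\le3r$. We show by induction on $n$ that, outside an event of probability $O(N^{-86})$,
\begin{equation}\label{ind}
\core(x)\subseteq X_t\quad\text{whenever }\rho(x)\le nL\text{ and }nt_0\le t\le t_2.
\end{equation}

If $\rho(x)=0$, then $X_t$ contains a stationary chain on $\{y\preceq x\}$ at all times. This gives the case $n=0$.

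Now let $(n-1)L<\rho(x)\le nL$. Split $\{y\preceq x\}$ into
\[
Q=\{y\preceq x:\ x_i-y_i<2L\text{ for all }i\}
\]
and the remaining downset $\zeta$. Each cube of $\zeta$ lies in $\core(x-Lu_i)$ for some $i$ with $x-Lu_i\preceq x$, and then $\rho(x-Lu_i)\le(n-1)L$. By induction, $\zeta\subseteq X_t$ from time $(n-1)t_0$ on. From that time, $X_t$ contains the chain on $[\zeta,\zeta\cup Q]$ started from $\zeta$. Since $Q$ has width $4L$, this chain is within $N^{-100}$ of stationarity at time $nt_0$. It therefore contains $\core(x)$ throughout $[nt_0,t_2]$, except with probability $3N^{-89}$.

Each cube $x$ contributes one such exceptional event, and a union bound proves \eqref{ind}.

\smallskip\noindent\emph{The other cubes coalesce.} Let $Z$ be the union of all the cores. It is a downset, and the rods of $R\setminus Z$ have at most $L$ cubes. Fix $y\notin Z$, and put
\[
B=\{x\in R\setminus Z:\ \dist(x,y)<4L\}.
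\]
Consider two chains that keep $Z$ present and move only inside $B$. The chain $Y^+$ keeps all of $R\setminus(Z\cup B)$ present and starts at time $t_1$ from its maximal state. The chain $Y^-$ keeps all of $R\setminus(Z\cup B)$ absent and starts at time $t_1$ from its minimal state. When \eqref{ind} holds, both chains in the lemma lie between $Y^-$ and $Y^+$ during $[t_1,t_2]$.

Since $B$ has width $8L$, both $Y^+$ and $Y^-$ are within $N^{-100}$ of their stationary distributions at time $t_2$. To compare these distributions, switch the cubes of $R\setminus(Z\cup B)$ from absent to present one at a time, in an order extending $\preceq$. By Lemma~\ref{decay}, each switch changes the probability that $y$ is present by at most $N^{-90}$. So $Y^+$ and $Y^-$ differ at $y$ with probability $O(N^{-87})$. A union bound over $y$ completes the proof.
\end{proof}

Taking $\sigma=\emptyset$ and $r=N$ gives $\Delta(t)\le N^{-7}$ for some $t=\tO(N\xi)$. By Lemma~\ref{delta}, this completes the proof of Theorem~\ref{main}.\qed

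\section{Cutoff and the lower bound}\label{cutoff}

A sequence of chains has \emph{cutoff} if $\tau(1-\varepsilon)/\tau(\varepsilon)\to1$ for every fixed $\varepsilon\in(0,1/2)$. We first bound the mixing window on an arbitrary solid region.

\begin{theorem}\label{window}
Fix $\varepsilon\in(0,1/2)$. For every solid region of width $N\ge2$ and span $\alpha$, and every $\lambda\ge1$,
\[
\tau(\varepsilon)-\tau(1-\varepsilon)=\tO(\alpha N^{1/2}\xi^{3/2}),
\]
where the constant depends only on $\varepsilon$.
\end{theorem}

For cubes, this window is shorter than the mixing time unless $\xi$ is within logarithmic factors of $N$.

\begin{theorem}\label{cube}
Let $R$ be the $h\times h\times h$ cube with $h\ge2$, which has width $N=2h-1$. For every $\lambda\ge1$,
\[
h^3\xi/128<\tau(1/4)=\tO(h^3\xi).
\]
There is a constant $C$ such that $\cM$ has cutoff as $h\to\infty$ along any sequence of biases with $\ln\lambda\ge(\ln h)^C/h$.
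\end{theorem}

\subsection{The mixing window}

The longest rod of missing cubes is concentrated. The argument is the usual bounded differences method for growth models, with the randomness attached to rods.

\begin{lemma}\label{conc}
Let $X_t$ be the chain started from $\emptyset$, with $N$ large and $t\le N^3$. There is a number $\Lambda^*$ such that
\[
\Pr\bigl[\,|\Lambda(X_t)-\Lambda^*|>\sqrt{t+1}\,\ln^3N\,\bigr]\le N^{-10}.
\]
\end{lemma}

\begin{proof}
Fix a direction $i$, and let $\Lambda_i=\max_v(\overline v-z_v)$, the maximum being over $i$-rods. Construct the chain by giving each $i$-rod an up clock of rate $1$ and a down clock of rate $1/\lambda$. By \eqref{heights}, an up ring replaces $z_v$ by the minimum of $z_v+1$, $\overline v$ and the heights of the rods preceding $v$. A down ring acts by the corresponding maximum. Neither map increases the $\ell^\infty$ distance between two height vectors.

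Divide $[0,t]$ into $\lceil t\rceil$ periods of length at most one. Discard all the rings of any period in which some rod has more than $\ln^2N$ rings. This affects the outcome with probability $O(N^6e^{-\ln^2N})$. After this truncation, changing the rings of one period changes $\Lambda_i(X_t)$ by at most $2\ln^2N$.

The periods are independent. By the bounded differences inequality, the truncated variable is within $\sqrt{t+1}\ln^3N$ of its mean, except with probability $2e^{-(\ln^2N)/2}$. Let $\Lambda^*$ be the largest of the three means.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{window}]
If $\beta\le1/N$ or $N$ is bounded, the claim follows from Theorem~\ref{main}. So assume $\beta\ge1/N$ and that $N$ is large in terms of $\varepsilon$. Put $t=\tau(1-\varepsilon)/(2\alpha)$, which is $\tO(N\xi)$ by Theorem~\ref{main}.

With probability at least $1/2$, the continuous chain makes at least $\tau(1-\varepsilon)$ steps by time $t$. So the law of $X_t$ is within $1-\varepsilon/2$ of $\pi$. By Lemma~\ref{deep}, $\pi(\Lambda>L)\le N^{-92}$. Hence $\Lambda(X_t)\le L$ with probability at least $\varepsilon/3$.

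Put $s=\sqrt{t+1}\ln^3N$. Lemma~\ref{conc} now forces $\Lambda^*\le L+s$. Therefore $\Lambda(X_t)\le L+2s$ with probability at least $1-N^{-10}$.

Apply Lemma~\ref{fill} from time $t$, with $r=\min\{N,L+2s\}$. It gives $\Delta(t+t')\le2N^{-7}$ for some
\[
t'=\tO(s\xi+\xi^2)=\tO(N^{1/2}\xi^{3/2}).
\]
By Lemma~\ref{delta}, $\tau(\varepsilon)\le\tau(1-\varepsilon)+\lceil2\alpha t'\rceil$.
\end{proof}

\subsection{The lower bound for cubes}

\begin{proof}[Proof of Theorem~\ref{cube}]
The upper bound is Theorem~\ref{main}. For the lower bound, start at $\emptyset$, let $1\le n\le h^3\xi/128$, and consider the event $A=\{|\sigma|\ge h^3/2\}$. Reflection and complementation show that $\pi(A)\ge1/2$. It suffices to prove that $A$ has probability less than $1/4$ after $n$ steps.

If $\beta>1$, then $\xi=1$ and $A$ cannot be reached in $n$ steps. So let $\beta\le1$, which gives $\xi\beta\le1$. The Carne--Varopoulos bound~\cite{Ca} says that a reversible chain satisfies
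\[
P^n(\sigma,\sigma')\le2\sqrt{\pi(\sigma')/\pi(\sigma)}\ e^{-d^2/(2n)},
\]
where $d$ is the distance from $\sigma$ to $\sigma'$ in the transition graph. For $\sigma'\in A$ with $d=|\sigma'|$, we have $\beta d/2\le d^2/(4n)$. Since $\xi\le2h$, we also have $d^2/(4n)\ge4h^2$. Hence $P^n(\emptyset,\sigma')\le2e^{-4h^2}$.

A downset is determined by $h$ staircase walks of length $2h$, so there are at most $4^{h^2}$ downsets. Thus $P^n(\emptyset,A)\le2\cdot4^{h^2}e^{-4h^2}<1/4$.

Finally, for $\varepsilon\le1/4$, Theorem~\ref{window} gives $1-\tau(1-\varepsilon)/\tau(\varepsilon)=\tO(\sqrt{\xi/h})$. This tends to zero when $h\ln\lambda\ge(\ln h)^C$ and $C$ is large enough. Larger values of $\varepsilon$ follow by monotonicity of $\tau$.
\end{proof}

\section{Conclusions}

In three dimensions the biased chain has the same time scales as in two. Counted in updates per diagonal and up to logarithms, mixing on a cube takes time $N^2$ when $\ln\lambda\le1/N$ and time $N/\ln\lambda$ when $1/N\le\ln\lambda\le1$. The same upper bounds hold for all boundaries, floors and ceilings.

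The results also apply to self-assembly with fluctuating bias. Suppose each cube has its own bias, and all these biases are at least $\lambda\ge e^{1/N}$. By monotonicity, that process contains the one with uniform bias $\lambda$. So after $\tO(\alpha N\xi)$ steps, with high probability every rod of missing cubes has length $O(\xi\ln N)$.

Several questions are not settled here. We have not removed the logarithmic factors. At $\lambda=1$ the conjectured order is $N^4\ln N$ steps, and we prove $O(N^4\ln^7N)$. We do not locate the cutoff beyond its order up to logarithms, and we do not decide whether it occurs when $N\ln\lambda$ is bounded. Finally, the method is specific to three dimensions. Lemma~\ref{incr} uses the fact that the slices are staircase walks, and it has no direct analogue in $\Z^d$ for $d\ge4$.

\end{document}
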